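\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\x}{{\bf x}}
\newcommand{\q}{{\bf q}}
\newcommand{\A}{{\bf A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\pp}{\langle p\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\tH}{\widetilde H}
\newcommand{\tO}{\widetilde O}
\newcommand{\Eddm}{E^{\rm DDM}}
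\newcommand{\Erpa}{E^{\rm RPA}}
\newcommand{\Ehf}{E^{\rm HF}}
\newcommand{\EQ}{E^{\rm Q}}
\newcommand{\Econf}{E^{\rm Q}_{\rm conf}}

\begin{document}
\title{\bf The correlation energy of atoms in very strong magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an atom with nuclear charge $Z$ and $N=\lambda Z$ electrons, $\lambda<2$, in a homogeneous magnetic field $B=\eta Z^3$, where $\eta$ exceeds a constant. Hainzl and Seiringer showed that their discrete density matrix (DDM) functional gives the ground state energy in the lowest Landau band up to $O(Z^{8/3}(\ln\eta)^2)$. We identify the difference up to an error $O(Z^{2-\gamma}(\ln\eta)^2)$, $\gamma>0$, uniformly in $B$. It consists of the exchange energy of the DDM minimizer and a correlation energy, which is given by the random phase approximation. The same expansion holds for the full Pauli Hamiltonian. For $\eta\to\infty$ we evaluate the correlation energy explicitly. For neutral atoms it is $-0.0181\ldots\times Z^2(\ln\eta)^2$.
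\end{abstract}

\section{Introduction}

To leading order, heavy atoms in strong magnetic fields are well understood through the work of Lieb, Solovej and Yngvason \cite{LSY94}. The present paper builds on the discrete density matrix theory of Hainzl and Seiringer \cite{HS00}. For very strong fields we determine the corrections to that theory, down to and including the energy of the electronic correlations.

In the units of \cite{HS00}, the atom is described by
\begin{equation}
H=\sum_{j=1}^N\Big(H_\A^{(j)}-\frac Z{|\x_j|}\Big)+\sum_{i<j}\frac1{|\x_i-\x_j|},
\qquad H_\A=[\boldsymbol\sigma\cdot(-i\nabla+\A)]^2,
\end{equation}
on $\bigwedge^N L^2(\R^3;{\mathbb C}^2)$, with $\A=\frac12(0,0,B)\times\x$. We write $\x=(\x_\perp,z)$, $p=-i\partial_z$, $\lambda=N/Z$ and $\eta=B/Z^3$. The lowest Landau band, with projector $\Pi$, is spanned by the spin-down functions $\phi_m(\x_\perp)u(z)$, $m\geq0$. Here $\phi_m$ has angular momentum $-m$, and
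\[
|\phi_m|^2=\frac B{2\pi}\frac{t^m}{m!}e^{-t},\qquad t=B|\x_\perp|^2/2 .
\]
On this band $H_\A=p^2$. Let $\EQ$ be the ground state energy of $H$. Let $\Econf$ be the lowest energy with all electrons in the lowest band, and $\Ehf$ the lowest energy of arbitrary Slater determinants.

The DDM energy $\Eddm$ is the minimum of
\begin{equation}\label{ddm}
\Tr[(p^2-Z/|\x|)\Gamma]+\frac12\iint\frac{\rho_\Gamma(\x)\rho_\Gamma(\x')}{|\x-\x'|}\,d\x\,d\x'
\end{equation}
over all $\Gamma=\sum_m|\phi_m\rangle\langle\phi_m|\otimes\Gamma_m$ with $0\leq\Gamma_m\leq1$ and $\Tr\Gamma\leq N$, where $\rho_\Gamma(\x)=\Gamma(\x,\x)$. The following is known.

\begin{thm}[Accuracy of DDM theory]\label{old}
{\rm(\cite{HS00}, Theorem 1.2)} With $c_\lambda$ depending only on $\lambda$,
\[
0\geq\Econf-\Eddm\geq-c_\lambda\min\big\{Z^{17/15}B^{2/5},\,Z^{8/3}(1+(\ln\eta)^2)\big\}.
\]
\end{thm}

For $B\gg Z^3$ the true size of the difference is predicted in \cite[Remark 6.1]{HS00} to be $Z^2\ln\eta\,\ln(B/Z^2)$. In \cite{HS01} the indirect Coulomb energy is bounded by this quantity for low energy states without correlations between different angular momenta.

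We now define the two correction terms. For $\lambda<2$ and large $\eta$ the minimizer of (\ref{ddm}) is a projector $P$ of rank $N$ (Theorem \ref{structure}). Its {\it exchange energy} is
\begin{equation}
X=\frac12\iint\frac{|P(\x,\x')|^2}{|\x-\x'|}\,d\x\,d\x'.
\end{equation}
Let $h=\Pi(p^2-Z/|\x|+\rho_P*|\x|^{-1})\Pi=\bigoplus_m h_m$ be the mean-field Hamiltonian. For a real test function $f$, let $V_f$ be the potential $\sqrt{4\pi}(-\Delta)^{-1/2}f$, compressed to the lowest band. The {\it response operator} $\chi(\omega)$ is given by
\begin{equation}\label{defchi}
\langle f,\chi(\omega)f'\rangle=i\int_0^\infty e^{-\omega t}\,\Tr\big(P\,[e^{ith}V_fe^{-ith},V_{f'}]\big)\,dt,\qquad\omega>0.
\end{equation}
It extends to a real trace class operator on $L^2(\R^3)$ with $\chi+\chi^*\geq0$ (Section \ref{secrpa}). The correlation energy in the {\it random phase approximation} (RPA) is
\begin{equation}
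\Erpa=\frac1{2\pi}\int_0^\infty\Dd(\chi(\omega))\,d\omega,\qquad
\Dd(\chi)=\ln\det(1+\chi)-\Tr\chi .
\end{equation}
Both $X$ and $\Erpa$ are determined by the DDM minimizer alone. Our main result is the following.

\begin{thm}[Corrections to $\Eddm$]\label{main}
Let $0<\lambda<2$ and $\gamma=10^{-5}$. There are constants $\eta_0,Z_0,C$, depending only on $\lambda$, such that for $Z\geq Z_0$, $N=\lambda Z\in{\mathbb N}$ and all $B\geq\eta_0Z^3$
\begin{equation}\label{maineq}
\big|E-(\Eddm-X+\Erpa)\big|\leq CZ^{2-\gamma}(\ln\eta)^2,
\end{equation}
both for $E=\Econf$ and for $E=\EQ$. Moreover,
\begin{equation}\label{hfeq}
\big|\Ehf-(\Eddm-X)\big|\leq CZ^{2-\gamma}(\ln\eta)^2.
\end{equation}
\end{thm}

We have not tried to optimize $\gamma$. The next theorem shows that the error is smaller than $\Erpa$ by a power of $Z$.

\begin{thm}[The correlation energy for $B\gg Z^3$]\label{limit}
Let $0<\lambda<2$, $\kappa=(2-\lambda)/4$ and $y=\frac14-\kappa^2$. If $Z\to\infty$ and $\eta\to\infty$, at arbitrary relative speed, then
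\begin{equation}\label{limeq}
\lim\frac{\EQ-\Ehf}{Z^2(\ln\eta)^2}=\lim\frac{\Erpa}{Z^2(\ln\eta)^2}=-\Cc(\lambda)<0,
\end{equation}
where
\begin{equation}\label{const}
\Cc(\lambda)=\frac y{2\pi}\int_\kappa^\infty\left(\frac{2x+\frac12}{x^2+\frac x2+y}-\frac1{x+\frac12}\right)\frac{dx}{\sqrt{x^2-\kappa^2}}-\frac\lambda8+\frac{\lambda^2}{24}.
\end{equation}
\end{thm}

Numerically, $\Cc(1)=0.0181\ldots$. Since the limit is a joint one, the correlation energy $\EQ-\Ehf$ has the exact order $Z^2(\ln\eta)^2$ also when $\eta$ is large and fixed. By \cite[Eq.~(43)]{HS01}, $X$ is at most of order $Z^2\ln\eta\,\ln(B/Z^2)$. For $B\geq Z^k$ with $k>3$, correlations therefore contribute to the {\it leading} term of $\Eddm-\Econf$, and exchange alone does not give its coefficient. Unlike Theorem \ref{old}, our results do not cover $\eta<\eta_0$ or $\lambda\geq2$; see Remark \ref{open}.

The RPA energy goes back to work on the electron gas, in particular \cite{GB57}. For the homogeneous gas it has been justified in the mean-field regime \cite{BNPSS21,CHN23,CHN24}, and the recent preprint \cite{J26} treats the thermodynamic limit. Our proof follows the formal derivation by coupling constant integration and the fluctuation-dissipation theorem \cite{NP58,LP75}. The interacting response is obtained from the equation of motion, as in \cite{EC59}, and the task is to control the errors. That correlations matter in very strong fields is suggested by \cite{BSY00}, where the limit $B\to\infty$ at fixed $N$ and $Z$ is shown to lead to one-dimensional bosons with delta interactions.

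In Section \ref{sechs} we compute the constant (\ref{const}). Sections \ref{secddm} and \ref{secrpa} contain the one-particle analysis and the limit of $\Erpa$. In Section \ref{secac} we prove a general estimate on the accuracy of the RPA for bounded interactions, and in Section \ref{secuv} we reduce $H$ to that situation. Theorem \ref{main} is proved in Sections \ref{secup} and \ref{seclow}.

\section{Comparison with the HS functional}\label{sechs}

The hyper-strong (HS) functional of \cite{LSY94} is $\int(\partial_z\sqrt\rho)^2-\rho(0)+\frac12\int\rho^2$. For $\int\rho=\lambda<2$ its minimizer is $\rho_*=\psi^2$, with
\[
\psi(z)=\frac{\sqrt2\,\kappa}{\sinh(\kappa|z|+z_0)},\qquad\tanh z_0=2\kappa .
\]
Let $h_*=p^2-\delta(z)+\rho_*$. One checks directly that $h_*\psi=-\kappa^2\psi$ and $\int\rho_*^2=\lambda^2/4-\lambda^3/12$. Since $h_*\geq0$ on functions vanishing at the origin, it has no other negative spectrum. With $e_*=\psi/\sqrt\lambda$ we thus have
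\begin{equation}\label{hsgap}
\epsilon_*:=h_*+\kappa^2\geq\kappa^2(1-|e_*\rangle\langle e_*|).
\end{equation}
The response operator of HS theory acts on $L^2(\R)$ and is given by
\[
\chi_*(\omega)=\psi\,\frac{2\epsilon_*}{\epsilon_*^2+\omega^2}\,\psi
=\psi\big[(\epsilon_*-i\omega)^{-1}+(\epsilon_*+i\omega)^{-1}\big]\psi .
\]

\begin{lem}[RPA energy of HS theory]\label{hsrpa}
$\displaystyle\frac1{2\pi}\int_0^\infty\Dd(\chi_*(\omega))\,d\omega=-\Cc(\lambda)<0$.
\end{lem}

\begin{proof}
The integral is negative because $\chi_*\geq0$ and $\chi_*\neq0$. To evaluate it, note that $\det(1+\chi_*)$ is the perturbation determinant of the system
\begin{equation}\label{bdg}
(\epsilon_*-i\omega)u_1+\rho_*(u_1+u_2)=0,\qquad(\epsilon_*+i\omega)u_2+\rho_*(u_1+u_2)=0
\end{equation}
relative to the system without the terms $\rho_*(u_1+u_2)$. It is the product of an odd and an even factor. These belong to the half-line $z>0$ with the boundary condition $\ell u=0$, where $\ell u=u(0)$ and $\ell u=u'(0)+\frac12u(0)$, respectively.

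Let $a^2=\kappa^2-i\omega$, $\re a>0$. Let $J$ and $J_0$ be the matrix solutions of the two systems that are asymptotic to ${\rm diag}(e^{-az},e^{-\bar az})$. By the Jost--Pais formula \cite{JP51,GM03}, each factor equals $\det(\ell J)/\det(\ell J_0)$. (Recall the reason. If $\psi$ is cut off at a large distance, $\chi_*$ is a trace class Volterra operator plus an operator of rank two. The resulting $2\times2$ determinant is this quotient, by Green's formula. The cutoff can be removed since both columns decay at the same rate.)

The function $\tau=\kappa\coth(\kappa z+z_0)$ satisfies $\tau'=\kappa^2-\tau^2=-\rho_*/2$ and $\tau(0)=\frac12$, so $\rho_*(0)=2y$. Substitution into (\ref{bdg}) verifies that
\[
J=\begin{pmatrix}(a+\tau)^2&\rho_*/2\\ \rho_*/2&(\bar a+\tau)^2\end{pmatrix}
{\rm diag}\Big(\frac{e^{-az}}{(a+\kappa)^2},\frac{e^{-\bar az}}{(\bar a+\kappa)^2}\Big).
\]
These are analogues of Kaup's solutions for the attractive soliton \cite{K90}. The matrix $J_0$ is diagonal, with entries $e^{-az}(a+\tau)/(a+\kappa)$ and its conjugate. The odd and even factors come out as
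\[
\frac{|a+\frac12|^4-y^2}{|a+\frac12|^2|a+\kappa|^2}\qquad\mbox{and}\qquad\frac{|a+\frac12|^2}{|a+\kappa|^2}.
\]
Write $a=x-ix'$ with $x=\kappa\cosh t$ and $x'=\kappa\sinh t$, so that $\omega=2xx'$. Then
\begin{equation}
\det(1+\chi_*)=\frac{(x+\frac12)(x^2+\frac x2+y)}{x(x+\kappa)^2}=:\prod_j(x+r_j)^{n_j}.
\end{equation}
Here $\sum n_j=\sum n_jr_j^2=0$ and $\sum n_jr_j=\lambda/2$. Let $f$ be the logarithm of the determinant. Using partial integration and $\int_0^\omega\re a^{-1}d\omega=2x'$, we obtain
\begin{align*}
\int_0^\omega(f-\lambda\re a^{-1})\,d\omega
&=\omega f-2\lambda x'+2\sum_jn_jr_j\int_0^t\frac{x^2-\kappa^2}{x+r_j}\,dt\\
&=\omega f-\lambda x'+2\sum_jn_jr_j(r_j^2-\kappa^2)\int_0^t\frac{dt}{x+r_j}.
\end{align*}
As $\omega\to\infty$, $\omega f-\lambda x'\to0$. The number $2r_j(r_j^2-\kappa^2)$ vanishes for $r_j=0,\kappa$. It equals $y$ for $r_j=\frac12$, and $-y$ for the two $r_j$ of the quadratic factor. The limit is therefore $-y$ times the integral in (\ref{const}).

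It remains to compare $\lambda\re a^{-1}$ with $\Tr\chi_*$. The former is the trace of the operator $\chi_{\rm free}$ obtained from $\chi_*$ by replacing $\epsilon_*$ with $p^2+\kappa^2$. The potential $\rho_*-\delta$ is a finite measure, so the resolvent identity gives $\|\chi_*-\chi_{\rm free}\|_1=O(\omega^{-3/2})$ for large $\omega$. For bounded $\omega$ this norm is bounded, by (\ref{hsgap}). Hence we may integrate under the trace, and the spectral theorem yields
\[
\frac1{2\pi}\int_0^\infty\Tr(\chi_{\rm free}-\chi_*)\,d\omega=\frac12\|\psi e_*\|^2=\frac\lambda8-\frac{\lambda^2}{24}.\qedhere
\]
\end{proof}

\section{Properties of the DDM minimizer}\label{secddm}

From now on $\lambda<2$ is fixed, $Z$ and $\eta$ are large, and $L=\ln\eta$. We measure lengths in units of $(ZL)^{-1}$, and energies and frequencies in units of $(ZL)^2$, without changing the notation. The field strength, the nuclear potential and the pair potential become
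\[
b=Z\eta/L^2\geq2Z,\qquad v(\x)=\frac1{L|\x|},\qquad w=v/Z .
\]
The error allowed in Theorem \ref{main} is now $CZ^{-\gamma}$.

Constants $c,C>0$ depend only on $\lambda$. We write $f\lesssim f'$ for $f\leq C(\ln Z)^Cf'$, also for quadratic forms, and use $\tO$ in the same sense. Schatten norms of operators are denoted by $\|\cdot\|_k$, and $\langle s\rangle=\sqrt{1+s^2}$. Put
\[
t_m=L^{-1}\ln_+\frac b{m+1},\qquad\alpha=(L^{-1}\ln L)^{1/2}.
\]
For $m\leq N$ we have $t_m-1=L^{-1}[\ln(Z/(m+1))-2\ln L]$. Hence, for $k\geq1$,
\begin{equation}\label{tm}
t_m\lesssim1,\qquad t_m\leq C\quad(m\geq N),\qquad\frac1N\sum_{m<N}|t_m-1|^k\leq C_k\alpha^2 .
\end{equation}
Let $v_m(z)$ be the average of $v(\x)$ with weight $|\phi_m(\x_\perp)|^2$. Let $v_{m,n}(z-z')$ be the average of $v(\x-\x')$ with weight $|\phi_m(\x_\perp)\phi_n(\x_\perp')|^2$. The next lemma is a variant of \cite[Lemma 2.1]{BSY00}.

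\begin{lem}[Delta approximation]\label{delta}
For $\|u\|_{H^1(\R)}\leq1$, uniformly in $z$, $m$ and $n$,
\[
v_m*|u|^2=t_m|u|^2+O(1/L),\qquad v_{m,n}*|u|^2=t_{\max\{m,n\}}|u|^2+O(1/L).
\]
Moreover, $v*|\phi_mu|^2\leq C(1+t_m)$ on $\R^3$.
\end{lem}

\begin{proof}
Splitting the integral at $|z-z'|=1$ and using the H\"older continuity of $|u|^2$, we get, uniformly in $r>0$,
\[
\int\frac{|u(z')|^2\,dz'}{\sqrt{r^2+(z-z')^2}}=\ln_+(r^{-2})\,|u(z)|^2+O(1).
\]
Let $m\geq n$ and $r=|\x_\perp-\x_\perp'|$, and put $s=br^2/(m+1)$. The mean of $r^{-1/2}$ over the direction of $\x_\perp$ is at most $C|\x_\perp|^{-1/2}$. So the average of $s^{-1/4}$ with weight $|\phi_m(\x_\perp)|^2$ is bounded, uniformly in $\x_\perp'$. This gives the last assertion. If $\x_\perp'$ is zero or is distributed according to $|\phi_n|^2$, then $s$ also has bounded mean. Hence so has $|\ln s|$, and the first two assertions follow.
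\end{proof}

Since $h_m\geq p^2-v_m$, the lemma implies
\begin{equation}\label{kin}
\pp^2\leq C\big(h_m+C(1+t_m)^2\big).
\end{equation}
Let $\mu_m\leq0$ be the bottom of the spectrum of $h_m$, and $e_m>0$ the normalized ground state when it exists. We use the following results of \cite{HS00} (Theorems 3.1, 3.6 and 3.12, Lemma 3.3, and Corollaries 3.4 and 3.7).
\begin{itemize}
\item[(i)] The functional (\ref{ddm}) has a unique minimizer $\Gamma$. It also minimizes $\Tr h\Gamma$ under the same constraints.
\item[(ii)] The sequence $\mu_m$ is non-decreasing, and $m(\mu_m-\mu_{m-1})$ is non-increasing for $m\geq1$.
\item[(iii)] $\Gamma_m=0$ for $m\geq N$. For large $\eta$, uniformly in $Z$, each $\Gamma_m$ has rank at most one.
\end{itemize}

\begin{thm}[Structure of the minimizer]\label{structure}
The minimizer is $P=\sum_{m<N}|\phi_me_m\rangle\langle\phi_me_m|$, and $\|e_m\|_{H^1}\leq C(1+t_m)$. As quadratic forms,
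\begin{align}
h_m&=h_*+O(\alpha+|t_m-1|)\pp^2&&(m\geq0),\label{hm1}\\
h_m&=t_mh_*+(1-t_m)p^2+O(\alpha)\pp^2&&(m\geq N).\label{hm2}
\end{align}
We have $\mu_N\leq-\kappa^2/2$, and apart from $\mu_m$ the spectrum of $h_m$ lies above $-\kappa^2/4$. Finally,
\begin{equation}\label{spacing}
\mu_m-\mu_{m-1}\geq\frac c{NL}\qquad(1\leq m\leq N).
\end{equation}
\end{thm}

\begin{proof}
By (i) and (iii), $\Gamma_m=n_m|e_m\rangle\langle e_m|$ with $0\leq n_m\leq1$, and $n_m=0$ for $m\geq N$. The bound on $e_m$ follows from (\ref{kin}). Let $\bar\rho=Z^{-1}\sum n_me_m^2$. By Lemma \ref{delta} and (\ref{tm}), the energy of $\Gamma$ divided by $Z$ equals, up to $O(\alpha^2)$,
\begin{multline*}
\frac1Z\sum_mn_m\|e_m'\|^2-\bar\rho(0)+\frac12\int\bar\rho^2\\
=-\kappa^2\lambda-\frac12\int\rho_*^2+\frac1Z\sum_mn_m\langle e_m,\epsilon_*e_m\rangle
+\kappa^2\Big(\lambda-\int\bar\rho\Big)+\frac12\int(\bar\rho-\rho_*)^2 .
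\end{multline*}
The last three terms are nonnegative. The same computation applies to the trial state with $\Gamma_m=|e_*\rangle\langle e_*|$ for $m<N$, and there they vanish. Thus $\|\bar\rho-\rho_*\|_{L^2}\leq C\alpha$. We insert this and Lemma \ref{delta} into
\[
h_m=p^2-v_m+Z^{-1}\sum_{j<N}n_j\,v_{m,j}*e_j^2
\]
and obtain (\ref{hm1}) and (\ref{hm2}).

In particular $\mu_N\leq-\kappa^2+C\alpha\leq-\kappa^2/2$. By (ii), $h$ has more than $N$ negative eigenvalues. So (i) forces $\Tr\Gamma=N$, that is, $n_m=1$ for $m<N$. On functions vanishing at the origin, $h_m\geq p^2-v_m\geq-C/L$. This gives the assertion on the rest of the spectrum.

For $n=\lceil b\rceil$ we have $t_n=0$, and hence $\mu_n\geq-C/L$. For $1\leq m\leq N$, (ii) yields
\[
\kappa^2/4\leq\mu_n-\mu_N\leq m(\mu_m-\mu_{m-1})\sum_{j=N+1}^n\frac1j\leq CNL\,(\mu_m-\mu_{m-1}).\qedhere
\]
\end{proof}

\section{Properties of $\Erpa$}\label{secrpa}

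We first decompose the interaction into modes. Recall that
\[
\Pi e^{i\q\cdot\x}\Pi=e^{-q_\perp^2/4b}\,U_{\q}\otimes e^{iq_zz},\qquad U_\q=e^{i\q_\perp\cdot{\bf R}},
\]
where $q_\perp=|\q_\perp|$ and ${\bf R}$ is the guiding center operator, with ${\bf R}^2\phi_m=(2m+1)b^{-1}\phi_m$. A {\it mode} is a pair $\xi=(\q,\varphi)\in\R^3\times\{0,\pi/2\}$. We set
\[
A_\xi=\re\big(e^{i\varphi}U_\q\otimes e^{iq_zz}\big),\qquad
\int d\xi=\sum_\varphi\int\frac{e^{-q_\perp^2/2b}\,d\q}{2\pi^2ZL|\q|^2},
\]
where $\re O=\frac12(O+O^*)$. Then $\|A_\xi\|\leq1$, $\sum_\varphi A_\xi^2=\Pi$, and
\begin{equation}\label{modes}
(\Pi\otimes\Pi)w(\Pi\otimes\Pi)=\int A_\xi\otimes A_\xi\,d\xi,\qquad X=\frac12\int\Tr(PA_\xi)^2\,d\xi .
\end{equation}
The marginal of the measure $Z\,d\xi$ in the variable $q_z$ has density at most
\begin{equation}\label{marg}
CL^{-1}\ln(1+2b/q_z^2)\lesssim1+\ln_+|q_z|^{-1}.
\end{equation}
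We shall also use that, for $\omega\geq0$,
\begin{equation}\label{shift}
\big\|(\pp^2+\omega)^{-1/2}e^{iq_zz}\pp^{-1}\big\|^2\leq2(1+\omega+q_z^2)^{-1}.
\end{equation}

Consider the Hilbert--Schmidt operators $O=(\Pi-P)OP$ as a real Hilbert space, with scalar product $\re\Tr O^*O'$. On it acts the particle-hole energy $\epsilon O=hO-Oh$. By Theorem \ref{structure}, $\epsilon\geq c/(NL)$. Put $g_\xi=(\Pi-P)A_\xi P$, and $gf=\int f(\xi)g_\xi\,d\xi$ for real $f\in L^2(d\xi)$. After Fourier transformation, and up to a null space, (\ref{defchi}) becomes
\begin{equation}\label{chig}
\chi(\omega)=2g^*(\epsilon-i\omega)^{-1}g .
\end{equation}
In particular $\chi+\chi^*\geq0$. Equivalently, $\chi$ has the kernel
\begin{equation}\label{FG}
\chi_{\xi\zeta}=\Tr PG_{\xi\zeta},\qquad G_{\xi\zeta}=i[F_\xi,A_\zeta],\qquad
F_\xi=\int_0^\infty e^{-\omega t}e^{ith}A_\xi e^{-ith}\,dt .
\end{equation}
We split $g=g^<+g^>$ and $\chi=\chi^<+\chi^>$ according to $\epsilon<\kappa^2/4$ and $\epsilon\geq\kappa^2/4$. Put $\Bb=(\epsilon+\omega)^{-1/2}g^>$.

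\begin{lem}[Bounds on the response]\label{resp}
We have $\|g^<\|_2^2\lesssim Z^{-1/2}L^{-1}$. The operator $\Bb$ is Hilbert--Schmidt, and for every set $\Sigma$ of modes
\begin{equation}\label{B4}
\|\Bb1_\Sigma\|_4^4\leq\frac C{1+\omega}\min\Big\{1,\sup_\Sigma\frac b{ZLq_\perp^2}\Big\}\int_\Sigma\frac{Z\,d\xi}{1+\omega+q_z^2}.
\end{equation}
\end{lem}

\begin{proof}
By Theorem \ref{structure}, $g^<$ only contains transitions $\phi_me_m\to\phi_ne_n$ with $m<N\leq n$. Such a transition contributes $\langle f,w*f\rangle$ to $\|g^<\|_2^2$, where $f=\bar\phi_n\phi_me_ne_m$. We use $|\q|^{-2}\leq q_\perp^{-2}$. In angular momentum $l=n-m$, the kernel $-2\ln|\x_\perp-\x_\perp'|$ reduces to $l^{-1}(r_{\min}/r_{\max})^l\leq l^{-1}$. Hence
\[
\langle f,w*f\rangle\leq\frac{\|e_m\|_\infty^2}{ZLl}\Big(\int|\phi_m\phi_n|\Big)^2
=\frac{\|e_m\|_\infty^2}{ZLl}\,\frac{(\frac{m+n}2)!^2}{m!\,n!}\lesssim\frac{e^{-l^2/4(N+l)}}{ZLl},
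\]
because $(\ln s!)''\geq1/(s+1)$. There are at most $l$ transitions with given $l$. Summation over $l$ gives the first claim.

Let $\Theta$ multiply the component with hole $\phi_me_m$ by $(1+t_m)^2$. If the particle is in channel $n$, then $\epsilon=h_n-\mu_m\geq h_n$, and (\ref{kin}) shows that
\[
1(\epsilon\geq\kappa^2/4)(\epsilon+\omega)^{-1}\leq C(1+t_n)^2(\pp^2+\omega)^{-1}.
\]
By (\ref{tm}) and the unitarity of $U_\q$,
\[
\sum_{m<N}\sum_{n\geq0}|\langle\phi_n,U_{\pm\q}\phi_m\rangle|^2(1+t_m)^6(1+t_n)^2\leq CZ .
\]
Together with (\ref{shift}), this bounds $\|\Theta\Bb1_\Sigma\|_2^2$ by $C$ times the integral in (\ref{B4}).

Next let $\tilde\rho=\sum_{m<N}(1+t_m)^{-4}|\phi_me_m|^2$. Then $\tilde\rho\leq Cb$, and $w*\tilde\rho\leq C$ by Lemma \ref{delta}. Dropping the projector $\Pi-P$, we find
\[
\|\Theta^{-1}\Bb1_\Sigma\|^2\leq C(1+\omega)^{-1}\|\tilde\rho^{1/2}w'\tilde\rho^{1/2}\|.
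\]
Here $w'$ is the Fourier multiplier $4\pi/(ZL|\q|^2)$, restricted to the momenta $\pm\q$ that occur in $\Sigma$. The last norm is at most $\|\tilde\rho\|_\infty\|w'\|$. Since $w'$ is dominated by convolution with $w$, Schur's test also bounds it by $\|w*\tilde\rho\|_\infty$. Now (\ref{B4}) follows from $\|\Bb1_\Sigma\|_4^2\leq\|\Theta^{-1}\Bb1_\Sigma\|\,\|\Theta\Bb1_\Sigma\|_2$.
\end{proof}

The lemma shows that $\chi$ is of trace class. With (\ref{marg}) it gives
\begin{equation}\label{chibounds}
\|\chi^<\|_1\lesssim\frac{Z^{-1/2}L^{-1}}{\omega+(ZL)^{-1}},\qquad
\|\chi^>\|_2\leq C\|\Bb\|_4^2\lesssim(1+\omega)^{-3/4}.
\end{equation}
By H\"older's inequality we also have
\begin{equation}\label{restrict}
\|\chi^>-1_\Sigma\chi^>1_\Sigma\|_2\leq C\|\Bb\|_4\|\Bb1_{\Sigma^c}\|_4 .
\end{equation}

If $\chi+\chi^*\geq0$, then $(1+\chi)^{-1}$ and $\chi(1+\chi)^{-1}$ are contractions. Along a line segment of such operators, $\Dd$ has the derivative $-\Tr[\dot\chi\,\chi(1+\chi)^{-1}]$. Consequently
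\begin{equation}\label{lip}
\begin{aligned}
|\Dd(\chi)-\Dd(\chi')|&\leq\|\chi-\chi'\|_2\,(\|\chi\|_2+\|\chi'\|_2),\\
|\Dd(\chi)-\Dd(\chi')|&\leq\|\chi-\chi'\|_1\min\{1,\|\chi\|+\|\chi'\|\}.
\end{aligned}
\end{equation}
Combining this with (\ref{chibounds}), we get
\begin{equation}\label{droplow}
\int_0^\infty|\Dd(\chi)-\Dd(\chi^>)|\,d\omega\lesssim Z^{-1/2},\qquad|\Dd(\chi^>)|\lesssim(1+\omega)^{-3/2}.
\end{equation}
In particular, $\Erpa$ is well defined and $|\Erpa|\lesssim1$.

For small $q_\perp$ the response is that of HS theory. To state this, let
\[
a_\xi=\cos(q_zz+\varphi),\qquad
k_{\xi\zeta}=\big\langle a_\xi e_*,\,2\epsilon_*(\epsilon_*^2+\omega^2)^{-1}a_\zeta e_*\big\rangle .
\]

\begin{lem}[Reduction to one dimension]\label{oned}
Let $\theta>0$ be small and $K\geq1$. Let $S$ be the sum of the projectors $|\phi_me_*\rangle\langle\phi_me_*|$ over a set of channels $m<M$ in which $\pm(h_m-h_*)\leq\theta\pp^2$. If both $\xi$ and $\zeta$ satisfy $|q_z|\leq K$ and $q_\perp\leq\theta\sqrt{b/M}$, then
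\[
\|S(G_{\xi\zeta}-k_{\xi\zeta})S\|\leq C\theta(\omega^{-1}+K^2\omega^{-2}).
\]
\end{lem}

\begin{proof}
Since $(\q_\perp\cdot{\bf R})^2\leq q_\perp^2{\bf R}^2$, we have
\begin{equation}\label{Aa}
\|(A_\xi-a_\xi)1(m<M)\|\leq2\theta .
\end{equation}
The operators $h$ and $a_\zeta$ conserve $m$. In $S[e^{ith}A_\xi e^{-ith},A_\zeta]S$ we may therefore replace both factors $A$ by $a$, with an error $C\theta$. The result is diagonal in $m$.

The groups $e^{ith_m}$ and $e^{ith_*}$ are uniformly bounded on $H^1$. By Duhamel's formula, their difference has norm at most $C\theta|t|$ from $H^1$ to $H^{-1}$. Multiplication by $a_\xi$ or $a_\zeta$ has norm at most $CK$ on $H^1$. So $h_m$ may be replaced by $h_*$, with an error $C\theta K^2t$. Integration against $ie^{-\omega t}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The first equality in (\ref{limeq}) follows from Theorem \ref{main}, which is proved independently below. We prove the second.

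Let $q_0^2=b/(ZL)=\eta/L^3$. Define $\Sigma_0=\{q_\perp\leq q_0\}$ and $\Sigma_j=\{2^{j-1}q_0<q_\perp\leq2^jq_0\}$ for $j\geq1$. On $\Sigma_j$, $j\geq1$, the marginal density of $Z\,d\xi$ in $q_z$ is at most $C/L$. So (\ref{B4}) gives
\[
\|\Bb1_{\Sigma_j}\|_4^4\leq C4^{-j}L^{-1}(1+\omega)^{-3/2}.
\]
On $\Sigma_0$ the marginal density is, for each $\varphi$,
\[
\varrho(q_z)=\frac{1+o(1)}{2\pi L}\ln(1+q_0^2/q_z^2).
\]
It is bounded by $C(1+\ln_+|q_z|^{-1})$ and tends to $1/2\pi$. Summing over $j$, we get $\|\Bb\|_4\leq C(1+\omega)^{-3/8}$, now without logarithmic factors. By (\ref{lip}), (\ref{droplow}), Lemma \ref{hsrpa} and dominated convergence, it suffices to show that $\Dd(\chi^>)\to\Dd(\chi_*)$ for fixed $\omega$.

Fix $K$ and let $\Sigma=\Sigma_0\cap\{|q_z|\leq K\}$. By (\ref{B4})--(\ref{restrict}),
\[
\limsup\|\chi^>-1_\Sigma\chi1_\Sigma\|_2\leq CK^{-1/4}.
\]
We apply Lemma \ref{oned} to the channels $N/L\leq m<N$, with $M=N$ and $\theta=C\alpha$. In these channels $\|e_m-e_*\|^2\leq C\alpha$, by (\ref{hm1}) and (\ref{hsgap}). Thus $\|P-S\|_1=o(N)$, and
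\[
\chi_{\xi\zeta}=Z\big(\lambda k_{\xi\zeta}+o(1)\big)\quad\mbox{uniformly on }\Sigma\times\Sigma .
\]
The kernel $k_{\xi\zeta}$ does not depend on the transverse momenta. Up to a null space, and up to $o(1)$ in Hilbert--Schmidt norm, $1_\Sigma\chi1_\Sigma$ is therefore unitarily equivalent to $\sqrt\varrho\,\lambda k\sqrt\varrho$ on $L^2([-K,K]\times\{0,\pi/2\})$. This operator converges in Hilbert--Schmidt norm to $\lambda k/2\pi$. Up to a null space, the limit is the real Fourier transform of $1(|p|\leq K)\chi_*1(|p|\leq K)$. We let $K\to\infty$ and use (\ref{lip}).
\end{proof}

\section{Integration over the coupling constant}\label{secac}

This section is independent of the atomic problem, and its constants are universal. Let $h$ be a semibounded self-adjoint operator. Let $P$ be a spectral projector of rank $N$ such that the spectrum of $h$ on $P$ lies below that on $1-P$. Let $A_\xi$ be a measurable family of self-adjoint contractions, indexed by a measure space of total mass $\sigma<\infty$. Define $F_\xi$, $G_{\xi\zeta}$ and $\chi$ by (\ref{FG}).

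On the space of $N$ fermions we write
\[
\dG(O)=\sum_{j=1}^NO_j,\qquad\wh O=\dG(O)-\Tr PO,\qquad\Nn=\dG(1-P),
\]
and consider
\begin{equation}\label{Hs}
H_0=\wh h\geq0,\qquad W=\frac12\int\wh A_\xi^{\,2}\,d\xi,\qquad E(s)=\inf{\rm spec}\,(H_0+sW).
\end{equation}
Expectation values in a normalized vector $\Psi$ are written $\langle\,\cdot\,\rangle_\Psi$.

\begin{lem}[Number estimates]
For a bounded self-adjoint $O$ and a projector $S$,
\begin{align}
\|\dG(O-SOS)\Psi\|&\leq2\sqrt N\,\|O\|\,\langle\dG(1-S)+1\rangle_\Psi^{1/2},\label{num1}\\
\|\wh O\Psi\|&\leq3\sqrt N\,\|O\|\,\langle\Nn+1\rangle_\Psi^{1/2}.\label{num2}
\end{align}
\end{lem}

\begin{proof}
For any bounded $D$, the Schwarz inequality gives
\begin{equation}\label{cs}
\|\dG(D)\Psi\|^2\leq N\langle\dG(D^*D)\rangle_\Psi .
\end{equation}
We use this for $D=O(1-S)$. For $D=(1-S)OS$ we use it in the identity $\|\dG(D)\Psi\|^2=\|\dG(D^*)\Psi\|^2+\langle\dG([D^*,D])\rangle_\Psi$. This proves (\ref{num1}). The operator $\wh{POP}$ is a one-body operator for the holes. It commutes with $\Nn$ and is bounded by $\|O\|\Nn$. Since $\Nn\leq N$, (\ref{num2}) follows.
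\end{proof}

\begin{thm}[Accuracy of the RPA]\label{abstract}
Let $2\leq T\leq\Omega$, $N\sigma\leq T$, $N^{-1/2}\leq\nu\leq1$ and $I=[\Omega^{-1},\Omega]$. Assume that
\begin{equation}\label{hyp}
\|\wh G_{\xi\zeta}(1+H_0)^{-1/2}\|\leq\nu N\qquad\mbox{for all $\xi,\zeta$ and all }\omega\in I.
\end{equation}
Then, for $0\leq s\leq2$,
\begin{equation}\label{abslow}
E(s)\geq\frac1{2\pi}\int_I\ln\det(1+s\chi)\,d\omega-C\Omega^8\nu .
\end{equation}
Assume in addition that $h\geq0$, $Ph\leq T$ and $A_\xi hA_\xi\leq Th$, and that the spectra of $h$ on $P$ and on $1-P$ have distance at least $1/T$. Then
\begin{equation}\label{absup}
E(s)\leq\frac1{2\pi}\int_I\ln\det(1+s\chi)\,d\omega+C\Omega^8\nu+CT^5\Omega^{-1/2}.
\end{equation}
\end{thm}

\begin{proof}
Since $W$ is bounded, $E$ is Lipschitz continuous. It is concave, and $E(0)=0$. The Slater determinant of $P$ gives $E(s)\leq sN\sigma/2\leq T$. Fix a point $s>0$ where $E$ is differentiable, and put $\tH=H_0+sW-E(s)$.

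We write the proof for a normalized $\Psi$ with $\tH\Psi=0$. If there is no ground state, take $\Psi$ in the spectral subspace $\tH\leq\tau$ and let $\tau\to0$. As $\wh A_\xi$ and $\wh F_\xi$ are bounded, this only adds terms that vanish in the limit, uniformly in $\xi$, $\zeta$ and $\omega\in I$.

By the Feynman--Hellmann principle and concavity,
\begin{equation}\label{fh}
2E'(s)=\int\|\wh A_\xi\Psi\|^2d\xi\leq T,\qquad\mbox{hence}\quad\int\|\wh A_\xi\Psi\|\,d\xi\leq T/\sqrt N .
\end{equation}
We introduce the interacting response, a trace class operator with kernel
\[
\chi^s_{\xi\zeta}=2\re\big\langle\wh A_\xi\Psi,(\tH-i\omega)^{-1}\wh A_\zeta\Psi\big\rangle .
\]
The spectral theorem gives
\begin{equation}\label{fdt}
E'(s)=\frac1{2\pi}\int_I\Tr\chi^s\,d\omega+\frac12\int\langle\wh A_\xi\Psi,f_\Omega(\tH)\wh A_\xi\Psi\rangle\,d\xi,
\end{equation}
where
\begin{equation}\label{fom}
0\leq f_\Omega(x)=1-\frac1\pi\int_I\frac{2x\,d\omega}{x^2+\omega^2}\leq\min\Big\{1,\frac1{\Omega x}\Big\}+\frac x\Omega .
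\end{equation}

{\it The equation of motion.} We have $i[h,F_\xi]=\omega F_\xi-A_\xi$ and $i[\wh F_\xi,\wh A_\zeta]=\chi_{\xi\zeta}+\wh G_{\xi\zeta}$. Computing $[\tH,\wh F_\xi]$, we obtain
\begin{equation}\label{eom}
(\omega-i\tH)\wh F_\xi\Psi=\wh A_\xi\Psi+s\int\chi_{\xi\zeta}\wh A_\zeta\Psi\,d\zeta+sY_\xi\Psi,
\end{equation}
with
\[
Y_\xi=\int\Big(\wh G_{\xi\zeta}\wh A_\zeta+\frac12\dG([A_\zeta,G_{\xi\zeta}])\Big)d\zeta .
\]
Since $\|G_{\xi\zeta}\|\leq2\Omega$, it follows from (\ref{hyp}) and (\ref{fh}) that
\begin{equation}\label{Y}
\|(1+H_0)^{-1/2}Y_\xi\Psi\|\leq T\nu\sqrt N+2T\Omega\leq3\Omega^2\nu\sqrt N .
\end{equation}
We take twice the real part of the scalar product of (\ref{eom}) with $(\tH-i\omega)^{-1}\wh A_\zeta\Psi$. The left side gives $\langle i[\wh F_\xi,\wh A_\zeta]\rangle_\Psi$. Thus $(1+s\chi)\chi^s=\chi+\Ee$, where
\[
\Ee_{\xi\zeta}=\langle\wh G_{\xi\zeta}\rangle_\Psi-2s\re\big\langle Y_\xi\Psi,(\tH-i\omega)^{-1}\wh A_\zeta\Psi\big\rangle .
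\]
As $W\geq0$, we have $1+H_0\leq2T+\tH$. Therefore $\|(1+H_0)^{1/2}(\tH-i\omega)^{-1}\|^2\leq3\Omega^3$, and
\[
|\Ee_{\xi\zeta}|\leq C\Omega^4\nu\big(N+\sqrt N\|\wh A_\zeta\Psi\|\big).
\]
Hence $\Tr\Ee=\int\Ee_{\xi\xi}\,d\xi$ and $\|\Ee\|_2$ are $O(\Omega^5\nu)$. Moreover $\|\chi\|_2\leq2\Omega^2$ and $\|(1+s\chi)^{-1}\|\leq1$. It follows that
\[
\Tr\chi^s-\partial_s\ln\det(1+s\chi)=\Tr\Ee-s\Tr[(1+s\chi)^{-1}\chi\Ee]=O(\Omega^7\nu).
\]
We insert this into (\ref{fdt}), drop the last term, and integrate over $s$. This proves (\ref{abslow}).

{\it The upper bound.} Now we must estimate the last term in (\ref{fdt}). Put $\omega=\Omega^{-1/2}$ and $\Pp=1(\tH\leq\omega)$. By (\ref{fom}),
\[
f_\Omega(\tH)\leq\Pp+\omega+\tH/\Omega .
\]
The middle term contributes at most $T\omega$.

For the last term we use $2\langle\wh A_\xi\Psi,\tH\wh A_\xi\Psi\rangle=\langle[\wh A_\xi,[\tH,\wh A_\xi]]\rangle_\Psi$. Our assumptions give $[A_\xi,[h,A_\xi]]\leq4Th$ as forms, and $\langle\dG(h)\rangle_\Psi\leq2NT$. The double commutator with $W$ has norm at most $CN^2\sigma$. So this term contributes at most $CT^3/\Omega$.

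For the first term we return to (\ref{eom}). On the range of $\Pp$ we have $1+H_0\leq3T$. Since $H_0\geq\Nn/T$, also $\Nn+1\leq3T^2$ there. Write $F_\xi=F'+F''$, where $F'$ commutes with $P$ and $F''$ is off-diagonal. Then $\pm\wh{F'}\leq2\Nn/\omega$. The representation
\[
(1-P)F_\xi P=i\int_0^\infty e^{-i\omega t}e^{-th}(1-P)A_\xi Pe^{th}\,dt
\]
and the gap show that $\|F''\|\leq T$. With (\ref{num2}) we obtain
\[
\|\Pp(\omega-i\tH)\wh F_\xi\Psi\|\leq2\omega\|\Pp\wh F_\xi\Psi\|\leq CT^2(1+\omega\sqrt N).
\]
We apply $\Pp$ to (\ref{eom}), invert $1+s\chi$, and use (\ref{Y}). The result is
\[
\int\|\Pp\wh A_\xi\Psi\|^2d\xi\leq CT^5(\nu^2+\Omega^{-1})+C\Omega^6\nu^2 .
\]
Integration of (\ref{fdt}) over $s$ now gives (\ref{absup}).
\end{proof}

\section{Large momenta and higher Landau bands}\label{secuv}

We return to the atom and fix the parameters
\begin{equation}\label{par}
K=Z^{1/10000},\quad T=K^3,\quad\Omega=K^{32},\quad\theta=Z^{-1/10},\quad M=\lceil e^{\theta L}\rceil .
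\end{equation}
Theorem \ref{abstract} will be applied to the set of modes
\[
\Xi=\begin{cases}\{|q_z|\leq K\}&\mbox{if }L\leq\sqrt Z,\\
\{|q_z|\leq K,\ q_\perp\leq\theta\sqrt{b/M}\}&\mbox{if }L>\sqrt Z.\end{cases}
\]
Let $\sigma$ be its measure. In the second case, the omitted modes with $|q_z|\leq K$ have measure at most
\begin{equation}\label{bad}
CK(ZL)^{-1}\ln(1+2M/\theta^2)\leq CK\theta/Z\leq C/(ZK).
\end{equation}
Together with (\ref{marg}) this gives, in both cases,
\begin{equation}\label{meas}
N\sigma\lesssim K,\qquad N\int_{\Xi^c}\langle q_z\rangle^{-2}d\xi\lesssim K^{-1}.
\end{equation}

Let $\Tt=1+H_\A$ and $\Pi^\perp=1-\Pi$. Recall that $H_\A\geq2b\,\Pi^\perp$. We extend $h$ and $A_\xi$ to the full one-particle space by setting $h=\frac12\Tt$ and $A_\xi=0$ on the range of $\Pi^\perp$. This does not change $\chi$. Let $H_0$ and $W$ be given by (\ref{Hs}), with the modes in $\Xi$.

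\begin{thm}[Reduction to a bounded interaction]\label{uv}
There is a number $0<\beta\lesssim K^{-1/2}$ such that, on the full $N$-particle space,
\begin{equation}\label{uvlow}
H-\Eddm\geq(1-\beta)H_0+(1-4Z^{-1/4})W-N\sigma/4-\beta .
\end{equation}
If all electrons are in the lowest band, then also
\begin{equation}\label{uvup}
H-\Eddm\leq(1+\beta)H_0+\beta\Nn+W-N\sigma/4+\beta .
\end{equation}
\end{thm}

\begin{proof}
For a two-body operator $O$ put
\[
\Ii(O)=\sum_{i<j}O_{ij}-\dG\big(\Tr_2[O(1\otimes P)]\big)+\tfrac12\Tr[O(P\otimes P)].
\]
Let $\Phi=v-w*\rho_P$ and $\tilde w=w-\int_\Xi A_\xi\otimes A_\xi\,d\xi$. Then
\begin{equation}\label{ident}
H-\Eddm=\dG(H_\A-\Phi)-\Tr hP+W-\tfrac\sigma4\dG(\Pi)+\Ii(\tilde w).
\end{equation}

{\it Step 1: The one-body term.} In the lowest band the first two terms of (\ref{ident}) equal $H_0$. On the full space we use the diamagnetic and Hardy inequalities, which give
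\begin{equation}\label{hardy}
|\x|^{-1}\leq b^{-1/2}(H_\A+2b).
\end{equation}
Hence $\Pi^\perp(H_\A-\Phi)\Pi^\perp\geq\frac34\Tt\Pi^\perp$. By the Schwarz inequality,
\[
H_\A-\Phi\geq h-4\Jj,\qquad\Jj=\Pi\Phi\Pi^\perp\Tt^{-1}\Phi\Pi=\bigoplus_m\Jj_m .
\]
We claim that
\begin{equation}\label{Jm}
\Jj_m\lesssim Z^{-1/2}(m+1)^{-3/2}\pp^2+Z^{-2}.
\end{equation}
For a function $f(r,z)$, $r=|\x_\perp|$, the Poincar\'e inequality of the gamma distribution (the spectral gap $1$ of the Laguerre operator) gives
\[
\|\Pi^\perp f\phi_mu\|^2\leq(2b)^{-1}\|(\partial_rf)\phi_mu\|^2 .
\]
For $f=v$ and $m\geq1$ the right side is at most $Cb^{1/2}m^{-3/2}\|u\|_\infty^2$, since $\int|\partial_rv|^2dz\leq Cr^{-3}$. For $f=w*\rho_P$ we use
\[
\|\nabla f\|_\infty\leq CZ^{-1}N^{1/3}\|\rho_P\|_\infty^{2/3}\lesssim(b/Z)^{2/3}.
\]
In both cases $\Tt^{-1}$ supplies another factor $(2b)^{-1}$. For $f=v$ and $m=0$ we use instead $\|\Tt^{-1/2}\Pi^\perp v^{1/2}\|^2\leq2b^{-1/2}$ and $v_0\lesssim\pp^2$. This proves (\ref{Jm}).

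Now $\Jj\leq2P\Jj P+2(1-P)\Jj(1-P)$, and $\dG(P\Jj P)\leq\Tr P\Jj\lesssim Z^{-1/2}$. Note that
\begin{equation}\label{part}
H_0\geq\dG\big((1-P)(h-\mu_N)\big).
\end{equation}
In the channels $m<N$ we have $(1-P)\pp^2(1-P)\lesssim(1-P)(h-\mu_N)$, by (\ref{kin}) and Theorem \ref{structure}. In the other channels $\Jj_m\lesssim Z^{-2}\pp^2$, and $\dG(\Tt)\lesssim H_0+N$. Altogether,
\[
\dG(\Jj)\lesssim Z^{-1/2}(H_0+1).
\]

{\it Step 2: A form bound.} We show that
\begin{equation}\label{form}
\pm\tilde w\lesssim Z^{-1}K^{-1/2}(\Tt_1+\Tt_2).
\end{equation}
By Lemma \ref{delta} and magnetic translation invariance, $w\lesssim Z^{-1}\Tt_1$ on the range of $\Pi\otimes\Pi$. By (\ref{hardy}), $w\leq2Z^{-3/2}(\Tt_1+\Tt_2)$ on its orthogonal complement. Since $w\geq0$, the Schwarz inequality shows that $w-(\Pi\otimes\Pi)w(\Pi\otimes\Pi)$ satisfies (\ref{form}).

There remain the modes in $\Xi^c$. Those with $|q_z|\leq K$ are covered by (\ref{bad}). For the others, let $f(k)$ be the Fourier transform of a two-particle function in $z_1$, and take norms in the remaining variables. By (\ref{marg}), the modulus of their contribution is
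\[
\lesssim Z^{-1}\iint_{|k-k'|>K}\|f(k)\|\,\|f(k')\|\,dk\,dk'\leq CZ^{-1}K^{-1/2}\int\langle k\rangle^2\|f(k)\|^2dk .
\]

{\it Step 3: Terms with at least two excitations.} Let $R=1(h\leq0)$, so that $P\leq R\leq\Pi$. Put $R^\perp=1-R$ and $\Tt_+=\dG(R^\perp\Tt R^\perp)$. From (\ref{kin}), (\ref{shift}), (\ref{part}) and $\mu_N\leq-\kappa^2/2$ we get
\begin{equation}\label{R}
\|\Tt^{1/2}R\|\lesssim1,\qquad\|RA_\xi R\|+\|\Tt^{-1/2}A_\xi R\|\lesssim\langle q_z\rangle^{-1},\qquad\Tt_+\lesssim H_0 .
\end{equation}
In $\Ii(\tilde w)$ we insert $1=R+R^\perp$ on both sides for each particle involved, and sort the terms by the number of factors $R^\perp$. This is familiar from the theory of mean-field bosons \cite{LNSS15}.

Let $\Psi_n$ be the component of $\Psi$ with $n$ particles in $R^\perp$. Let ${\mathcal R}_j$ be the projector on the states in which exactly $j$ of the particles $1$ and $2$ are in $R^\perp$. By permutation symmetry, (\ref{R}) and $\Tt_+\geq\dG(R^\perp)$,
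\[
\|(\Tt_1+\Tt_2)^{1/2}{\mathcal R}_j\Psi_n\|^2\lesssim\frac{(n/N)^j}{n+1}\,\|(\Tt_++1)^{1/2}\Psi_n\|^2,\qquad j=0,1,2.
\]
Only components with $|n-n'|\leq2$ are coupled. For $j+j'\geq2$, (\ref{form}) therefore gives
\[
N^2\big|\langle\Psi,{\mathcal R}_j\tilde w_{12}{\mathcal R}_{j'}\Psi\rangle\big|\lesssim K^{-1/2}\langle\Tt_++1\rangle_\Psi .
\]
The same bound holds for the one-body term with two factors $R^\perp$, because $\pm\Tr_2[\tilde w(1\otimes P)]\lesssim K^{-1/2}\Tt$.

{\it Step 4: The remaining terms.} Put $r_\xi=\wh{RA_\xi R}$ and $D_\xi=R^\perp D_\xi'$, where
\[
D'_\xi=1_{\Xi^c}(\xi)A_\xi R+e^{q_\perp^2/4b}\,\Pi^\perp\cos(\q\cdot\x+\varphi)R .
\]
The terms of $\Ii(\tilde w)$ with at most one factor $R^\perp$ add up to
\begin{equation}\label{rest}
\frac12\int_{\Xi^c}\big[r_\xi^2-\dG((RA_\xi R)^2)\big]d\xi+2\re\int\big[\dG(D_\xi)r_\xi-\dG(D_\xi A_\xi R)\big]d\xi .
\end{equation}
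With $p_\A=-i\nabla+\A$ we have $[p_\A,e^{i\q\cdot\x}]=\q\,e^{i\q\cdot\x}$. Hence
\[
\|(p_\A^2+b)^{-1/2}e^{i\q\cdot\x}(p_\A^2+b)^{-1/2}\|\leq Cb^{-1/2}(b+|\q|^2)^{-1/2}.
\]
Since $p_\A^2\leq H_\A+b$, this implies $\|\Tt^{-1/2}\Pi^\perp e^{i\q\cdot\x}R\|^2\lesssim(b+|\q|^2)^{-1}$. By (\ref{meas}) and (\ref{R}), the numbers $d_\xi=\|\Tt^{-1/2}D'_\xi\|$ thus satisfy
\[
N\int_\Xi d_\xi^2\,d\xi\lesssim Z^{-1/2},\qquad N\int_{\Xi^c}d_\xi^2\,d\xi\lesssim K^{-1}.
\]
Furthermore, by (\ref{cs}),
\[
\|\dG(D_\xi^*)\Psi\|^2\leq Nd_\xi^2\langle\Tt_+\rangle_\Psi,\qquad
|\langle\dG(D_\xi A_\xi R)\rangle_\Psi|\leq\sqrt N\,d_\xi\|RA_\xi R\|\langle\Tt_+\rangle_\Psi^{1/2}.
\]
The second and the fourth term in (\ref{rest}) therefore have expectation $\tO(K^{-1})\langle\Tt_++1\rangle_\Psi$.

For the lower bound we complete the square on $\Xi^c$:
\[
\tfrac12r_\xi^2+2\re\big(\dG(D_\xi)r_\xi\big)\geq-2\,\dG(D_\xi)\dG(D_\xi^*).
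\]
This costs $\tO(K^{-1})\Tt_+$. On $\Xi$ we use
\[
2|\langle\dG(D_\xi)r_\xi\rangle_\Psi|\leq Z^{-1/4}\|r_\xi\Psi\|^2+Z^{1/4}\|\dG(D_\xi^*)\Psi\|^2 .
\]
By (\ref{num1}), $\|r_\xi\Psi\|^2\leq2\|\wh A_\xi\Psi\|^2+8N\langle\Tt_++1\rangle_\Psi$. So these modes cost $4Z^{-1/4}W+\tO(KZ^{-1/4})(\Tt_++1)$. This proves (\ref{uvlow}).

If all electrons are in the lowest band, $\dG(D_\xi^*)\Psi=0$ for $\xi\in\Xi$. Moreover, (\ref{num2}), (\ref{meas}) and (\ref{R}) give $\int_{\Xi^c}r_\xi^2\,d\xi\lesssim K^{-1}(\Nn+1)$. The Schwarz inequality now yields (\ref{uvup}).
\end{proof}

The cutoffs also have little effect on $X$ and $\Erpa$.

\begin{lem}[Removal of the cutoffs]\label{stab}
We have
\begin{equation}\label{first}
\frac12\int_\Xi\|g_\xi\|_2^2\,d\xi=\frac{N\sigma}4-X+\tO(K^{-1}).
\end{equation}
Let $0\leq\delta\leq K^{-1/4}$, and let $\chi_\delta$ be the response operator of $h+\delta(1-P)$, restricted to $\Xi$. Then, for $|s-1|\leq K^{-1/4}$ and $I=[\Omega^{-1},\Omega]$,
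\begin{equation}\label{second}
\frac1{2\pi}\int_I\ln\det(1+s\chi_\delta)\,d\omega=\frac s{2\pi}\int_I\Tr\chi_\delta\,d\omega+\Erpa+\tO(K^{-1/4}).
\end{equation}
\end{lem}

\begin{proof}
Since $\|g_\xi\|_2^2=\Tr PA_\xi^2-\Tr(PA_\xi)^2$, (\ref{first}) follows from (\ref{modes}), (\ref{meas}) and (\ref{R}).

The operator $\chi_\delta$ arises from (\ref{chig}) by replacing $\epsilon$ with $\epsilon+\delta$ and $g$ with $g1_\Xi$. So (\ref{chibounds}) and (\ref{droplow}) also hold for $s\chi_\delta$. By (\ref{B4}) and (\ref{meas}), $\|\Bb1_{\Xi^c}\|_4^4\lesssim K^{-1}(1+\omega)^{-1}$. With (\ref{restrict}) we conclude that
\[
\|s\chi_\delta^>-\chi^>\|_2\lesssim K^{-1/4}(1+\omega)^{-5/8}.
\]
By (\ref{lip}), the corresponding values of $\Dd$ differ by $\tO(K^{-1/4})(1+\omega)^{-11/8}$, which is integrable. By (\ref{droplow}), the frequencies outside $I$ contribute $\tO(\Omega^{-1/2})$ to $\Erpa$.
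\end{proof}

\section{Upper bound to the QM energy}\label{secup}

We work in the lowest band and open an artificial gap. Let $\delta=K^{-1/4}\geq\beta$ and $s=(1+\beta)^{-1}$. By (\ref{uvup}),
\[
\Econf-\Eddm\leq(1+\beta)\inf{\rm spec}\,(H_0+\delta\Nn+sW)-N\sigma/4+\beta .
\]
We apply Theorem \ref{abstract} to $h+\delta(1-P)+C(\ln Z)^2$. By (\ref{kin}) and (\ref{hm1}), this operator is bounded above and below by $\pp^2$, up to logarithmic factors. Since $A_\xi\pp^2A_\xi\leq CK^2\pp^2$ on $\Xi$, the additional assumptions for (\ref{absup}) hold with $T=K^3$. By (\ref{num2}) and $\Nn\leq T(H_0+\delta\Nn)$, hypothesis (\ref{hyp}) holds with $\nu=6\Omega\sqrt{T/N}$. With the choice (\ref{par}), both error terms in (\ref{absup}) are $O(K^{-1})$.

By (\ref{fom}),
\[
\frac1{2\pi}\int_I\Tr\chi_\delta\,d\omega\leq\frac12\int_\Xi\|g_\xi\|_2^2\,d\xi .
\]
We have $(1+\beta)s=1$ and $|\Erpa|\lesssim1$. Lemma \ref{stab} therefore gives
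\begin{equation}\label{upper}
\EQ\leq\Econf\leq\Eddm-X+\Erpa+\tO(K^{-1/4}).
\end{equation}

\section{Lower bound to the QM energy}\label{seclow}

Here no gap may be added, and (\ref{hyp}) has to come from $h$ itself. If $L\leq\sqrt Z$, the level spacing (\ref{spacing}) keeps most electrons in $P$. For larger $L$ the spacing becomes too small. In that case, however, the response hardly depends on which of the channels $m<M$ are occupied. Accordingly we set
\[
S=P\quad\mbox{if }L\leq\sqrt Z,\qquad S=\sum_{m<M}|\phi_me_*\rangle\langle\phi_me_*|\quad\mbox{if }L>\sqrt Z .
\]

\begin{lem}[Concentration]\label{conc}
We have
\begin{equation}\label{conceq}
\dG(1-S)+1\leq CN\theta\,(1+H_0).
\end{equation}
Moreover, (\ref{hyp}) holds for $\xi,\zeta\in\Xi$ with $\nu=C\Omega^3\theta^{1/2}$.
\end{lem}

\begin{proof}
Let $L\leq\sqrt Z$, and count energies from $\mu_N$. By (\ref{spacing}), $j$ holes in $P$ cost at least $cj^2/(NL)$. Particles outside $P$ have nonnegative energy. Thus $\Nn^2\leq CNL\,H_0$, and $\Nn\leq CZ^{3/4}(1+H_0)$. This proves (\ref{conceq}), and (\ref{hyp}) follows from (\ref{num2}).

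Let $L>\sqrt Z$. Then $\alpha\leq\theta^2$, and
\[
t_m=\big[1-L^{-1}\ln(m+1)\big]_++O(\theta^2).
\]
In particular $t_m-1$ is $O(\theta^2)$ for $m<N$ and $O(\theta)$ for $m<M$, while $t_m\leq1-\theta/2$ for $m\geq M$. By Theorem \ref{structure}, with $t=\min\{t_m,1\}$,
\[
h_m+\kappa^2=\big[t\epsilon_*+(1-t)(p^2+\kappa^2)\big]+O(\theta^2)\pp^2\qquad\mbox{for all }m.
\]
The bracket is at least $c\pp^2-C$. By (\ref{hsgap}) it is also at least $\kappa^2(1-t|e_*\rangle\langle e_*|)$. Hence
\[
h+\kappa^2\geq c\theta(1-S)-C\theta^2,\qquad\Tr P(h+\kappa^2)\leq CN\theta^2 .
\]
It follows that $\dG(1-S)\leq C(\theta^{-1}H_0+N\theta)$, which implies (\ref{conceq}).

We now use (\ref{num1}) with $O=G_{\xi\zeta}-k_{\xi\zeta}$, and Lemma \ref{oned} with $C\theta$ in place of $\theta$. For $\omega\in I$ they give
\[
\|(\dG(G_{\xi\zeta})-Nk_{\xi\zeta})\Psi\|\leq CN\big(\Omega\theta^{1/2}+K^2\Omega^2\theta\big)\langle1+H_0\rangle_\Psi^{1/2}.
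\]
The Slater determinant of $P$ is annihilated by $H_0$. Taking it for $\Psi$, we see that $Nk_{\xi\zeta}$ may be replaced by $\Tr PG_{\xi\zeta}$. This proves (\ref{hyp}).
\end{proof}

We can now apply (\ref{abslow}) on the full one-particle space, with $s=(1-4Z^{-1/4})/(1-\beta)$. The error term is $C\Omega^{11}\theta^{1/2}=CK^{352-500}$. By (\ref{uvlow}) and (\ref{second}) with $\delta=0$,
\[
\EQ-\Eddm\geq\frac{1-4Z^{-1/4}}{2\pi}\int_I\Tr\chi_0\,d\omega-\frac{N\sigma}4+\Erpa-\tO(K^{-1/4}).
\]
On $\Xi$ we have $\langle g_\xi,\epsilon g_\xi\rangle\lesssim NK^2$. So (\ref{fom}) and Lemma \ref{resp} yield
\[
\frac12\int_\Xi\|g_\xi\|_2^2\,d\xi-\frac1{2\pi}\int_I\Tr\chi_0\,d\omega
=\frac12\int_\Xi\langle g_\xi,f_\Omega(\epsilon)g_\xi\rangle\,d\xi\lesssim Z^{-1/2}+K^3/\Omega .
\]
With (\ref{first}) and $N\sigma\lesssim K$ we arrive at
\begin{equation}\label{lower}
\EQ\geq\Eddm-X+\Erpa-\tO(K^{-1/4}).
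\end{equation}
Since $K^{-1/4}=Z^{-1/40000}$, the bounds (\ref{upper}) and (\ref{lower}) prove (\ref{maineq}).

It remains to prove (\ref{hfeq}). The Slater determinant of $P$ has energy $\Eddm-X$, which gives the upper bound. Let $\Psi$ be any Slater determinant of energy at most $\Eddm$, with one-particle density matrix $P'$. By (\ref{uvlow}), $\langle H_0\rangle_\Psi\lesssim K$. Hence $\|(1-S)P'\|_2^2\lesssim NK\theta$ by (\ref{conceq}). A second moment is at least the variance, so
\begin{equation}\label{var}
\langle\wh A_\xi^{\,2}\rangle_\Psi\geq\Tr P'A_\xi^2-\Tr(P'A_\xi)^2 .
\end{equation}
If $L\leq\sqrt Z$, then $\|P'-P\|_2^2\lesssim NK\theta$. If $L>\sqrt Z$, then (\ref{Aa}) gives
\[
\|P'(A_\xi^j-\langle e_*,a_\xi^je_*\rangle)P'\|_2^2\lesssim NK\theta\qquad(j=1,2,\ \xi\in\Xi),
\]
and the same holds with $P$ in place of $P'$. In both cases the right side of (\ref{var}) differs by $\tO(N\sqrt{K\theta})$ from its value at $P$, which is $\|g_\xi\|_2^2$. We insert this into (\ref{uvlow}) and use (\ref{first}). The result is
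\[
\Ehf\geq\Eddm-X-\tO(K^{-1/2}).
\]
This completes the proof of Theorem \ref{main}.\qed

\begin{rem}[The remaining parameter range]\label{open}
One would like to know the correlation energy for all $B\gg Z^{4/3}$ and all $\lambda$. This is not achieved here. Theorem \ref{abstract} is insensitive to the number of levels occupied in a channel, but the verification of (\ref{hyp}) rests on Theorem \ref{structure}. For small $\eta$ several levels per channel are filled. The monotonicity proved in \cite{HS00} then controls only sums of eigenvalues, and we cannot exclude that a positive fraction of the electrons sits at the Fermi energy. For $\lambda\geq2$ the gap (\ref{hsgap}) closes.
\end{rem}

\end{document}
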